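\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[text={6.5in,9in},centering]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Le}{\mathsf P}
\newcommand{\X}{\mathcal X}
\newcommand{\V}{\mathcal V}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\mathbf k}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[The kinetic limit of 3D MHD]{The kinetic limit and the perpendicular energy cascade of 3D incompressible magnetohydrodynamic turbulence}
\author{Claude}
\date{Autonomous unpublished manuscript}

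\begin{document}

\begin{abstract}
The weak turbulence limit of the ideal 3D MHD equations near a uniform magnetic field is constructed. Gaussian trains of Alfv\'en waves of amplitude $\eps$ and length $\ell\eps^{-2}$, with $\ell$ small but fixed, are shown to generate global smooth solutions with high probability. As $\eps\to0$, these solutions are approximated, uniformly in time, by free waves modulated by an explicit random isometry. It follows that no energy is transferred to smaller scales along the field. A scenario is identified in which a fixed fraction of the energy is transferred to smaller scales across it.
\end{abstract}
\maketitle

\section{Introduction}

In many astrophysical plasmas, turbulence develops on top of a magnetic field which is much stronger than its fluctuations. The fluctuations then consist of Alfv\'en waves running along the field in two opposite directions, and only waves running against each other interact. Iroshnikov and Kraichnan \cite{Ir,Kr} observed that one encounter deforms a wave by a relative amount comparable to the amplitude $\eps$, and that these deformations add up like a random walk. Energy should therefore move between scales after a time of order $\eps^{-2}$, the \emph{kinetic time}. Shebalin, Matthaeus and Montgomery \cite{SMM} added that the transfer should occur only in the directions perpendicular to the field. These ideas grew into the theory of \emph{weak MHD turbulence}, whose central object is the kinetic equation of Galtier, Nazarenko, Newell and Pouquet \cite{GNNP}.

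The foundations of this theory have long been debated. Three-wave interactions were claimed to be empty in \cite{SG}, and were shown not to be in \cite{NB}. It was argued in \cite{GS} that interactions of all orders contribute comparably, a view which was opposed in \cite{GNNP,LG}. The treatment of modes with zero parallel wavenumber was questioned in \cite{SNY}. All of these arguments are formal. They leave open whether smooth solutions of the ideal equations survive until the kinetic time, and whether they have a limit there.

On the mathematical side, Bradshaw and Gruji\'c \cite{BG} derived an energy cascade and locality of the flux from the 3D MHD equations under a hypothesis on the Taylor micro-scale of the solution. Their argument does not see a guide field, and they pointed to the anisotropic problem as one to which analysis might contribute. Near a uniform field, global smooth solutions were constructed by Bardos, Sulem and Sulem \cite{BSS} (cf.\ also \cite{HXY,CL,WZ}). The smallness conditions in these works control the integral of the amplitude along the field. For trains of $N$ wavelengths this requires $\eps N\ll1$, and random trains this short cross each other essentially unchanged. In wave turbulence, the kinetic time was reached for the cubic Schr\"odinger equation by Deng and Hani \cite{DH}. Long-time results for quasilinear equations can be found in \cite{DIP,Lu}. To our knowledge, the kinetic time has not been reached for an inviscid fluid equation.

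The purpose of this paper is to construct the kinetic limit of the full ideal 3D MHD system on $\T^2\times\R$. We take Gaussian trains with $N=\ell\eps^{-2}$, so that $\eps N\to\infty$ and the trains interact for a fixed multiple of the kinetic time. In Section \ref{sec:global} we show that, with probability at least $1-Ce^{-c/\ell}$, the Picard series converges geometrically to a global smooth solution (Theorem \ref{thm:global}). In Section \ref{sec:limit} we identify the limit $\eps\to0$ (Theorem \ref{thm:limit}). Each parallel Fourier mode of a wave is acted on by a random isometry, given by a convergent series of iterated stochastic integrals to which all orders contribute. In Section \ref{sec:aniso} we deduce that the energy spectrum converges and that the parallel spectrum is frozen for all time. We also show that the mean perpendicular transfer is given, to leading order in $\ell$, by the collision operator of \cite{GNNP} (Theorem \ref{thm:spectrum}). Section \ref{sec:scenario} exhibits a direct cascade through a range of perpendicular scales. No hypothesis is made on the solution.

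There are two obstacles. The equations lose derivatives, and on the kinetic scale the data behave like white noise along the field. We remove the first by using Lagrangian coordinates which follow the field lines (cf.\ \cite{EM,XZ}), together with a recursion for Taylor coefficients of the kind introduced for the Euler equations in \cite{FZ}. The system then resembles a one-dimensional wave map equation with Brownian data. Such wave maps were constructed by Bringmann, L\"uhrmann and Staffilani \cite{BLS}, from whom we borrow the idea of writing a solution as a rough wave times a modulation. We control the modulations with tools from rough path theory \cite{Ly,Gu,FH} (cf.\ \cite{CG} for two parameters). The new ingredient, described in Section \ref{sec:rough}, is an algebra of modulations on which the Duhamel operators and the nonlocal pressure act with bounds independent of $N$.

The limitations should be stated. The cross-section is fixed, the initial spectrum has compact support, and $\ell$ must be small depending on this spectrum. We do not obtain a power law such as $k_\perp^{-2}$, and we do not claim that the mean spectrum obeys a closed equation.

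\section{Rough signals and their modulations}\label{sec:rough}

Let $N\ge1$ and $\jb\sigma=1+|\sigma|$. In this section $J=[s,s']$ denotes an interval with $0<|J|\le N$, and $\rho(J)=(|J|/N)^{2/5}$. Fix a finite family of smooth complex \emph{signals} $\xi_j$, supported in $[-2N,2N]$ and not all zero. For $\alpha=(j,\sigma)$ with $\sigma\in\R$, put $\xi_\alpha(u)=\jb\sigma^{-1}\xi_j(u+\sigma)$. The translates are included because the pressure is nonlocal.

\begin{definition}\label{def:H}
The \emph{roughness} of the signals is the least number $H$ such that, for all $\alpha$, $\beta$ and $J$,
\[
\bigg|\int_J\xi_\alpha\bigg|\le H\rho(J),\qquad
\bigg|\iint_{s<u<u'<s'}\xi_\alpha(u)\xi_\beta(u')\,du\,du'\bigg|\le H^2\rho(J)^2 .
\]
We write $\eta_\alpha=\xi_\alpha/H$.
\end{definition}

A \emph{test functional} on $C(\R)$ is a map sending $f$ to one of
\[
f(s),\qquad \frac{f(s')-f(s)}{\rho(J)},\qquad \frac1{\rho(J)^2}\int_J\big(f(u)-f(s)\big)\eta_\alpha(u)\,du .
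\]
For $f\in C(\R^m)$, let $\|f\|_{\mathcal D}$ be the supremum of $|(\vartheta_1\otimes\dots\otimes\vartheta_m)f|$ over all test functionals $\vartheta_1,\dots,\vartheta_m$. This norm is symmetric in the variables, and it is unchanged if we add a variable on which $f$ does not depend.

\begin{lemma}\label{lem:D}
The following operations are bounded for $\|\cdot\|_{\mathcal D}$, with bounds independent of $N$ and of the signals:
\begin{itemize}
\item[(i)] the integration $f\mapsto\int_{-\infty}^{u_1}f(u,u_2,\dots,u_m)\eta_\beta(u)\,du$;
\item[(ii)] restriction to the diagonal $u_1=u_2$;
\item[(iii)] multiplication of two functions.
\end{itemize}
Translation by $\sigma$ in one variable has norm at most $\jb\sigma$.
\end{lemma}

\begin{proof}
Test functionals in the other variables commute with these operations. We may thus take $m=1$ in (i) and $m=2$ in (ii), with $\|f\|_{\mathcal D}=1$. Let $J_1=[s,s'']$ and $J_2=[s'',s']$ be the two halves of $J$. We use the sewing argument of \cite{Gu}. If $E(J)=o(|J|)$ locally uniformly, and
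\begin{equation}\label{eq:sew}
|E(J)-E(J_1)-E(J_2)|\le C\rho(J)^3
\end{equation}
for all $J$, then $|E(J)|\le C'\rho(J)^3$. This follows by repeated halving, since $\rho^3$ is the power $6/5$ of the length.

(i) Call the integral $F$. We have $|\int_Jf\eta_\beta|\le2\rho(J)$, and the support of $\eta_\beta$ is covered by four intervals of length $N$. This controls the first two kinds of functionals of $F$. For the third, put
\[
E(J)=\int_J\bigg(F(u)-F(s)-f(s)\int_s^u\eta_\beta\bigg)\eta_\alpha(u)\,du .
\]
Then $E(J)-E(J_1)-E(J_2)$ equals
\[
\int_{J_1}\big(f-f(s)\big)\eta_\beta\,\int_{J_2}\eta_\alpha+\big(f(s'')-f(s)\big)\iint_{s''<u<u'<s'}\eta_\beta(u)\eta_\alpha(u') ,
\]
so \eqref{eq:sew} holds. Hence $|\int_J(F-F(s))\eta_\alpha|\le\rho(J)^2+C\rho(J)^3\le C\rho(J)^2$.

(ii) Only the third kind of functional needs an argument. Let $\square(A)$ be the rectangular increment of $f$ over a rectangle $A$. Then
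\[
f(u,u)-f(s,s)=[f(u,s)-f(s,s)]+[f(s,u)-f(s,s)]+\square([s,u]^2).
\]
When integrated against $\eta_\alpha$ over $J$, each bracket gives at most $\rho(J)^2$. For $E(J)=\int_J\square([s,u]^2)\eta_\alpha(u)\,du$, the difference $E(J)-E(J_1)-E(J_2)$ is
\[
\int_{J_2}\Big(\square(J_1\times J_1)+\square(J_1\times[s'',u])+\square([s'',u]\times J_1)\Big)\eta_\alpha(u)\,du .
\]
Each of the three terms is at most $\rho(J)^3$, so \eqref{eq:sew} applies again.

For (iii), note that $\|f\otimes g\|_{\mathcal D}=\|f\|_{\mathcal D}\|g\|_{\mathcal D}$ and apply (ii) $m$ times. The last assertion follows from $\jb{\sigma'-\sigma}\le\jb\sigma\jb{\sigma'}$.
\end{proof}

\begin{definition}
For $i,i'\in\{0,1\}$, let $\X^{ii'}$ be the normed space of functions of $(r,s)\in\R^2$ whose unit ball is the closure, under locally uniform convergence, of the absolutely convex hull of the functions
\[
\eta_\alpha(r)^i\,\eta_\beta(s)^{i'}f(r,s),\qquad\|f\|_{\mathcal D}\le1 .
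\]
The space $\X^i$ of functions of one variable is defined in the same way. Given a further finite family $g=(g_j)$ of bounded continuous functions, $\X_g^{1i'}$ and $\X^1_g$ are defined with $\eta_\alpha(r)$ replaced by $g_j(r+\sigma)/(H\jb\sigma)$.
\end{definition}

The Duhamel operators in null coordinates are
\[
I_+f(r,s)=\frac12\int_s^rf(r,u)\,du,\qquad I_-f(r,s)=\frac12\int_s^rf(u,s)\,du .
\]

\begin{lemma}\label{lem:X}
The following hold with absolute constants.
\begin{itemize}
\item[(a)] Multiplication maps $\X^{ii'}\times\X^{jj'}$ to $\X^{i+j,i'+j'}$ when $i+j\le1$ and $i'+j'\le1$, and likewise in one variable. An element of $\X^i$ lies in $\X^{i0}$ as a function of $r$, and in $\X^{0i}$ as a function of $s$.
\item[(b)] The maps $I_+:\X^{i1}\to\X^{i0}$, $I_-:\X^{1i}\to\X^{0i}$ and $\int_{-\infty}^{\,\cdot}:\X^1\to\X^0$ are bounded.
\item[(c)] The map $f\mapsto\int f(r+\sigma,s+\sigma)\,d\mu(\sigma)$ has norm at most $\int\jb\sigma^4d|\mu|$ on each space, and likewise in one variable.
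\end{itemize}
Parts (a) and (c), and the assertion on $I_+$, remain true when the factor depending on $r$ is taken from $g$. Moreover,
\begin{equation}\label{eq:point}
|f(r,s)|\le\|f\|_{\X^{00}},\qquad|f(r,s)|\le H^{-1}\|f\|_{\X^{10}_g}\sup_{j,\sigma}\frac{|g_j(r+\sigma)|}{\jb\sigma}.
\end{equation}
\end{lemma}

\begin{proof}
On the generating functions, (a) and (b) follow from Lemma \ref{lem:D}. For example, $I_+(\eta_\beta(s)f)=\frac12(F(r,r)-F(r,s))$, where $F$ is the integral in part (i) of that lemma, taken in the second variable. The bounds pass to the closed convex hulls because the operations are continuous under locally uniform convergence. For $\int_{-\infty}^{\,\cdot}$ this uses the fact that the $L^1$ norms of the generators over $\{|u|>L\}$ tend to zero uniformly as $L\to\infty$, thanks to the weight $\jb\sigma^{-1}$. A translation by $(\sigma,\sigma)$ costs at most $\jb\sigma^2$ on the modulation and $\jb\sigma$ on each signal. This gives (c), since the average is a locally uniform limit of Riemann sums. Finally, \eqref{eq:point} is clear on generators.
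\end{proof}

Random signals have roughness of order $\sqrt N$. We use Wick's formula, and the bound $\|F\|_{L^d}\le C_nd^{n/2}\|F\|_{L^2}$, $d\ge2$, for Gaussian polynomials of degree at most $n$ (cf.\ \cite{Ja}).

\begin{lemma}\label{lem:gauss}
Let $\varphi\in C_c^\infty(-1,1)$ and $\xi_j(u)=\int_{-N}^N\varphi(u-y)\,dB_j(y)$, where the $B_j$ are fixed linear combinations of independent Brownian motions. Then, uniformly in $N\ge1$ and $d\ge20$,
\[
\|H\|_{L^d}\le C\sqrt{dN},\qquad\E\int\sup_\alpha|\xi_\alpha(r)|^2\,dr\le CN .
\]
In particular $\PP(H>y\sqrt N)\le Ce^{-cy^2}$.
\end{lemma}

\begin{proof}
Fix integers $m,m'$, and consider the unweighted translates of the signals with $\sigma\in[m,m+1]$ or $\sigma'\in[m',m'+1]$. Let $X_J$ be the supremum, over these, of the moduli of the single integrals and of the square roots of the moduli of the double integrals in Definition \ref{def:H}.

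The covariances of the $\xi_j$ and their derivatives are bounded, and vanish at separations larger than $2$. By Wick's formula, the single and double integrals have $L^2$ norms at most $C|J|^{1/2}$ and $C|J|$ respectively, and so do their derivatives in $\sigma$ and $\sigma'$. Sobolev embedding in $(\sigma,\sigma')$ gives $\|X_J\|_{L^d}\le C\sqrt{d|J|}$.

Let $X_n$ be the maximum of $X_J$ over the dyadic intervals of length $2^{-n}N$. At most $C2^n$ of these have $X_J\neq0$, so $\|X_n\|_{L^d}\le C2^{n/d-n/2}\sqrt{dN}$. Any $J$ is a union of non-overlapping dyadic intervals, with at most two of each length. A double integral over $J$ is the sum of the double integrals over the pieces and of products of single integrals. Hence
\[
X_J\le C\rho(J)H_{mm'},\qquad H_{mm'}=\sum_{n\ge0}2^{2n/5}X_n,\qquad\|H_{mm'}\|_{L^d}\le C\sqrt{dN}.
\]
The first claim follows from $H^d\le C^d\sum_{m,m'}(\jb m\jb{m'})^{-d/2}H_{mm'}^d$. The second follows from $\sup_\alpha|\xi_\alpha(r)|^2\le C\sum_{j,m}\jb{r-m}^{-2}\sup_{[m,m+1]}|\xi_j|^2$.
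\end{proof}

\section{The 3D MHD equations and random wave trains}\label{sec:setting}

We work on $\T^2\times\R$, where $\T^2=(\R/2\pi\mathbb Z)^2$ carries normalized measure, and write $x=(x_\perp,x_3)$. Let $u$ be the velocity, $B=e_3+b$ the magnetic field, and $z^\pm=u\pm b$. The ideal MHD system is
\begin{equation}\label{eq:mhd}
L_\pm z^\pm=\B(z^\mp,z^\pm),\qquad\dv z^\pm=0,
\end{equation}
where $L_\pm=\partial_t\mp\partial_3$, $\B(z',z)=-\Le(z'\cdot\nabla z)$, and $\Le$ is the Leray projection. In the coordinates $r=x_3+t$, $s=x_3-t$, the operator $I_\pm$ inverts $L_\pm$ with zero initial value.

We write $g_k(x_3)$ for the horizontal Fourier coefficients of $g$, and $\hat g(k,\kappa)=\int g_ke^{-i\kappa x_3}dx_3$. The symbol of $\Le$ at $\kk=(k,\kappa)$ is denoted by $P_\kk$. It is smooth in $\kappa$ for each $k$, with $P_{(0,\kappa)}=\mathrm{diag}(1,1,0)$.

Fix a finite set $\Lambda=-\Lambda\subset\mathbb Z^2$ and $\kappa_0>0$. For $p\in\Lambda$, let $\psi^\pm_p$ be $3\times3$ matrix-valued functions with
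\[
\hat\psi^\pm_p\in C_c^\infty(-\kappa_0,\kappa_0),\qquad P_{(p,\kappa)}\hat\psi^\pm_p(\kappa)=\hat\psi^\pm_p(\kappa),\qquad\psi^\pm_{-p}=\overline{\psi^\pm_p}.
\]
Let $W_p^\pm$ be standard $\mathbb C^3$-valued Brownian motions (real for $p=0$) with $W^\pm_{-p}=\overline{W_p^\pm}$, and otherwise independent. For $0<\ell\le1$ and $N=\ell\eps^{-2}\ge1$, the data are
\begin{equation}\label{eq:data}
z^\pm(0)=\eps\zeta^\pm,\qquad\zeta^\pm(x)=\sum_{p\in\Lambda}e^{ip\cdot x_\perp}\,\frac1\eps\int_{-\ell}^\ell\psi_p^\pm(x_3-\eps^{-2}\theta)\,dW_p^\pm(\theta).
\end{equation}
Away from the ends of the interval $|x_3|<N$, the $\zeta^\pm$ are, up to negligible errors, independent homogeneous Gaussian fields with spectra
\[
Q^\pm(p,\kappa)=\hat\psi_p^\pm(\kappa)\hat\psi_p^\pm(\kappa)^*,
\]
extended by zero to $p\notin\Lambda$. The mean energy is of order $\ell$. From now on, constants may depend on $\Lambda$, $\kappa_0$ and the $\psi_p^\pm$, but not on $\eps$ or $\ell$.

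Choose a real, even $\varphi\in C_c^\infty(-1,1)$ with integral one and $\hat\varphi\ne0$ on $[-\kappa_0,\kappa_0]$. Our signals are
\[
\xi_j(u)=\frac1\eps\int_{-\ell}^\ell\varphi(u-\eps^{-2}\theta)\,dW_j(\theta),
\]
where $W_j$ runs over the components of the $W_p^\pm$. Lemma \ref{lem:gauss} applies to them. Each $\zeta_p^\pm$ is a convolution of signals with the Schwartz function whose Fourier transform is $\hat\psi_p^\pm/\hat\varphi$.

Let $\V$ be the space of divergence-free Schwartz fields with Fourier support in $\Lambda\times[-\kappa_0,\kappa_0]$. For $g\in\V$ put
\[
g^\star(r)=\sup_{x_\perp,\sigma}\frac{|g(x_\perp,r+\sigma)|}{\jb\sigma}.
\]
Then $g^\star\in L^2(\R)$ and $g^\star(r+\sigma)\le\jb\sigma g^\star(r)$. We have $\zeta^\pm\in\V$, and Lemma \ref{lem:gauss} gives
\begin{equation}\label{eq:star}
\E\,\eps^2\|(\zeta^\pm)^\star\|_{L^2}^2\le C\ell .
\end{equation}
The Picard terms are defined by $w_0^\pm[g]=g(x_\perp,x_3\pm t)$ and
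\begin{equation}\label{eq:picard}
w_n^\pm[g]=\sum_{i+j=n-1}I_\pm\B\big(z_i^\mp,w_j^\pm[g]\big),\qquad z_n^\pm=w_n^\pm[\zeta^\pm].
\end{equation}
The $n$-th term has Fourier support in a ball of radius $C(n+1)$. Reflection in $x_3$ exchanges the two signs and preserves $H$, so we give proofs for the sign $+$.

Freeze the sample, fix $T>0$, and let $\lambda$ be a real parameter. For small $\lambda$, the system \eqref{eq:mhd} with data $\lambda\zeta^\pm$ has an $H^\infty$ solution on $[-T,T]$. So does the linear problem
\[
L_+w=\B(z^-,w),\qquad w(0)=\lambda g .
\]
By the usual energy estimates, these solutions have the asymptotic expansions $\sum\lambda^{n+1}z_n^\pm$ and $\sum\lambda^{n+1}w_n^+[g]$ in every Sobolev norm. We use them only to derive identities between Taylor coefficients, so it does not matter how small $\lambda$ must be. For instance, conservation of $\|w\|_{L^2}$ gives
\begin{equation}\label{eq:cons}
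\sum_{i+j=n}\big\langle w_i^+[g](t),w_j^+[g](t)\big\rangle_{L^2}=0,\qquad n\ge1 .
\end{equation}

We now pass to Lagrangian variables. For small $\lambda$, the contraction principle solves
\[
\mathring Y(x)=\int_{-\infty}^{x_3}b\big(0,(x_\perp,y)+\mathring Y(x_\perp,y)\big)\,dy .
\]
The diffeomorphism $\mathring X=\mathrm{id}+\mathring Y$ satisfies $\partial_3\mathring X=B(0)\circ\mathring X$. It preserves volume, since $\dv B=0$ and its Jacobian tends to $1$ as $x_3\to-\infty$. Let $X=\mathrm{id}+Y$ be the flow of $u$ composed with $\mathring X$. Both $\partial_3X$ and $B\circ X$ solve $\partial_tf=(\nabla u\circ X)f$, so they coincide. Therefore $L_\mp Y=z^\pm\circ X$. With $(\nabla f)_{ij}=\partial_jf_i$, set
\begin{gather*}
D=\nabla Y,\qquad M=I+D,\qquad v^\pm=z^\pm\circ X,\qquad A^\pm=\nabla v^\pm,\\
G=L_+A^+,\qquad V=w\circ X,\qquad F=L_+V .
\end{gather*}
A ring denotes the value at $t=0$. The choice $g=\zeta^+$ gives $V=v^+$, and we then write $F^+$ for $F$. All these quantities have asymptotic expansions in $\lambda$ and, apart from $M$, vanish at $\lambda=0$.

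\begin{lemma}\label{lem:lag}
At $t=0$,
\begin{equation}\label{eq:init}
\begin{gathered}
\mathring V=\lambda g\circ\mathring X,\qquad\mathring v^\pm=\lambda\zeta^\pm\circ\mathring X,\qquad\mathring A^\pm=\lambda(\nabla\zeta^\pm\circ\mathring X)(I+\mathring D),\\
\mathring Y=\frac12\int_{-\infty}^{x_3}(\mathring v^+-\mathring v^-),\qquad\mathring D=\frac12\int_{-\infty}^{x_3}(\mathring A^+-\mathring A^-).
\end{gathered}
\end{equation}
The evolution is given by
\begin{equation}\label{eq:duh}
\begin{gathered}
V=\mathring V(r)+I_+F,\qquad A^+=\mathring A^+(r)+I_+G,\qquad A^-=\mathring A^-(s)+I_-G,\\
Y=\mathring Y(s)+I_-v^+,\qquad D=\mathring D(s)+I_-A^+ .
\end{gathered}
\end{equation}
Finally, with $\mathcal R_{ij}=\partial_i\partial_j\Delta^{-1}$,
\begin{equation}\label{eq:ell}
\begin{aligned}
F&=-\Le(D^TF)+(I-\Le)\big((I-M^{-1})F+M^{-1}A^-M^{-1}V\big),\\
G_{ij}&=\mathcal R_{ij}\tr\big(G(I-M^{-1})+A^+M^{-1}A^-M^{-1}\big)+\sum_l\mathcal R_{jl}\,(G^TD-D^TG)_{il}.
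\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The identities \eqref{eq:init} restate the definitions. Those in \eqref{eq:duh} follow by integrating along characteristics, since $L_-Y=v^+$ and $L_-A^-=L_-L_+D=G$.

Write $L_+w+z^-\cdot\nabla w=-\nabla\mathfrak q$. The chain rule gives $F=-\nabla\mathfrak q\circ X$. Hence $M^TF$ is a gradient, and $\Le F=-\Le(D^TF)$. Since $\det M=1$, the Piola identity gives $\dv(M^{-1}V)=0$. Applying $L_+$ and using $L_+M=A^-$, we find that $M^{-1}F-M^{-1}A^-M^{-1}V$ is divergence-free. This proves the formula for $F$.

If $\mathfrak p$ is the total pressure, then $G=\nabla F^+=-(\nabla^2\mathfrak p\circ X)M$. Thus $M^TG$ is symmetric, that is, $G-G^T=G^TD-D^TG$. Also
\[
\tr(GM^{-1})=-\Delta\mathfrak p\circ X=\tr(\nabla z^+\nabla z^-)\circ X=\tr(A^+M^{-1}A^-M^{-1}).
\]
It remains to note that every gradient in $L^2$ satisfies $G_{ij}=\mathcal R_{ij}\tr G+\sum_l\mathcal R_{jl}(G_{il}-G_{li})$.
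\end{proof}

\section{Global regularity at the kinetic scale}\label{sec:global}

The main estimate is deterministic. It contains no factorial and no power of $N$ other than through $H$.

\begin{proposition}\label{prop:key}
There is a constant $C_1$ such that, for all $g\in\V$, $n\ge0$ and $(t,x)$,
\[
|w_n^\pm[g](t,x)|\le C_1(C_1H)^n\,g^\star(x_3\pm t).
\]
\end{proposition}

\begin{proof}
For a trigonometric polynomial in $x_\perp$, we take as norm in any of the spaces of Section \ref{sec:rough} the sum of the norms of its horizontal Fourier coefficients. The family defining $\X_g$ consists of the components of the $g_p$, $p\in\Lambda$. Lemma \ref{lem:X} remains valid.

On the mode $k=0$, the operator $\mathcal R_{ij}$ is a constant. On a mode $k\ne0$, the operator $\Delta^{-1}$ has kernel $-e^{-|k||\sigma|}/(2|k|)$. Hence $\mathcal R_{ij}$ is convolution with a bounded multiple of the Dirac mass plus a function bounded by $C|k|e^{-|k||\sigma|}$. By Lemma \ref{lem:X}(c), the $\mathcal R_{ij}$ and $\Le$ are bounded on all our spaces. On $\V$, each $\partial_j$ is, mode by mode, a constant or convolution with a fixed Schwartz function. Hence, for every multi-index $\nu$,
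\begin{equation}\label{eq:der}
\|\partial^\nu\zeta^\pm\|_{\X^1}+\|\partial^\nu g\|_{\X^1_g}\le C^{|\nu|+1}H .
\end{equation}

Let $y_n$ be the sum of the norms of the coefficients of $\lambda^n$ in the unknowns, measured as follows:
\begin{gather*}
\mathring Y,\mathring D\in\X^0,\qquad\mathring v^\pm,\mathring A^\pm\in\X^1,\qquad\mathring V\in\X^1_g,\qquad Y,D\in\X^{00},\\
v^+,A^+\in\X^{10},\qquad A^-\in\X^{01},\qquad V\in\X_g^{10},\qquad F^+,G\in\X^{11},\qquad F\in\X_g^{11}.
\end{gather*}
Put $y=\sum_{n\ge1}y_n\lambda^n$, and let $\ll$ denote coefficientwise inequality of formal series.

Expanding the compositions in \eqref{eq:init} by Taylor's formula and using \eqref{eq:der}, we see that the series of norms of $\mathring V$, $\mathring v^\pm$ and $\mathring A^\pm$ are $\ll C\lambda He^{Cy}$. By Lemma \ref{lem:X}(b), so are those of $\mathring Y$ and $\mathring D$. Next insert $M^{-1}=\sum_m(-D)^m$ in \eqref{eq:ell}. Each resulting monomial is at least quadratic. Apart from factors $D$, it contains either a single $F$ or $G$, or exactly one factor carrying a signal in $r$ and one carrying a signal in $s$. By Lemma \ref{lem:X}(a), the series of norms of $F$, $F^+$ and $G$ are $\ll Cy^2(1-Cy)^{-2}$. The remaining unknowns are controlled by these through \eqref{eq:duh} and Lemma \ref{lem:X}(b).

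At each order, these steps use only coefficients which have already been treated. Thus all coefficients are trigonometric polynomials in $x_\perp$ of finite norm, and
\[
y\ll C\lambda He^{Cy}+Cy^2(1-Cy)^{-2}.
\]
By the implicit function theorem, the corresponding equation has a solution which is analytic in $\lambda H$ near zero and vanishes there. By induction it majorizes $y$. Consequently $y_n\le(CH)^n$.

We return to Eulerian variables. Since $X$ preserves volume, $\int w\phi=\int V\,\phi(x+Y)$ for every test function $\phi$. Expanding in $\lambda$ gives the identity of formal series
\[
w=\sum_\nu\frac{(-\partial)^\nu}{\nu!}\big(Y^\nu V\big).
\]
The coefficient of $\lambda^{n+1}$ in $Y^\nu V$ is a sum of at most $2^n$ products. By \eqref{eq:point}, it is bounded pointwise by $C^{n+1}H^ng^\star(r)$. Let $\Pi_n$ be a rescaled smooth frequency cut-off at scale $C(n+1)$, so that $w_n^+[g]=\Pi_nw_n^+[g]$. The kernel of $\partial^\nu\Pi_n$ has $L^1$ norm, with weight $\jb{x_3}$, at most $C(C(n+1))^{|\nu|}$. Therefore
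\[
|w_n^+[g]|\le C^{n+1}H^ng^\star(r)\sum_\nu\frac{(C(n+1))^{|\nu|}}{\nu!}=C^{n+1}e^{3C(n+1)}H^ng^\star(r).\qedhere
\]
\end{proof}

Define the event $\Omega_\eps=\{C_1\eps H\le1/2\}$.

\begin{theorem}\label{thm:global}
For all $0<\ell\le1$ and $0<\eps\le\sqrt\ell$, we have $\PP(\Omega_\eps)\ge1-Ce^{-c/\ell}$. On $\Omega_\eps$, the ideal MHD system \eqref{eq:mhd} with data \eqref{eq:data} has a unique global solution in $C^\infty(\R;H^\infty)$. It is given by $z^\pm=\sum_{n\ge0}\eps^{n+1}z_n^\pm$, and
\[
|z^\pm(t,x)|\le2C_1\eps\,(\zeta^\pm)^\star(x_3\pm t).
\]
\end{theorem}

\begin{proof}
The probability bound follows from Lemma \ref{lem:gauss}, since $\eps\sqrt N=\sqrt\ell$. On $\Omega_\eps$, Proposition \ref{prop:key} bounds the $n$-th term of the series by $C_12^{-n}\eps(\zeta^\pm)^\star(x_3\pm t)$. This term has frequencies at most $C(n+1)$, so the series converges in every $H^m$, uniformly in time. By \eqref{eq:picard}, the sum solves \eqref{eq:mhd}. Uniqueness follows from the $L^2$ estimate for the difference of two smooth solutions.
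\end{proof}

\section{The kinetic limit}\label{sec:limit}

From now on $t\ge0$, and $R=\eps^2r\ge S=\eps^2s$ are the slow null coordinates. For $|\kappa|<\kappa_0$, let $\V_\kappa\subset L^2(\T^2;\mathbb C^3)$ be the space of sums $\sum_{p\in\Lambda}f_pe^{ip\cdot x_\perp}$ with $P_{(p,\kappa)}f_p=f_p$. We first describe the limit object.

Unfolding \eqref{eq:picard} writes $w_n^+[g]$ as a sum over binary trees with $n$ vertices. One leaf, the \emph{carrier}, holds $g$. Each of the other $n$ leaves holds $\zeta^+$ or $\zeta^-$. At a vertex, two plane waves with amplitudes $f'$ and $f$ are combined by the symbol of $\B$,
\begin{equation}\label{eq:vertex}
(f',f)\mapsto-i(\kk\cdot f')P_\kk f,
\end{equation}
where $\kk$ is the sum of their wave vectors. If we drop these symbols, and put scalar functions $g,h_1,\dots,h_n$ on the leaves, then induction shows that the tree $\mathcal T$ evaluates to
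\begin{equation}\label{eq:scalar}
2^{-n}g(r)\int_{\Delta_{\mathcal T}(r,s)}h_1(u_1)\cdots h_n(u_n)\,du .
\end{equation}
Here $\Delta_{\mathcal T}(r,s)\subset[s,r]^n$ is cut out by inequalities between the $u_i$, because each operator $I_+$ introduces a variable smaller than those of its subtrees, and each $I_-$ a larger one. An ordering of the $n$ leaves is \emph{admissible} if it respects these inequalities. The same holds for the sign $-$, with $g(s)$ in place of $g(r)$.

\begin{definition}\label{def:U}
The operator $U_n^\pm(R,S;\kappa):\V_\kappa\to L^2(\T^2;\mathbb C^3)$ is $2^{-n}$ times the following sum. Sum over the trees of $w_n^\pm$, over the admissible orderings, and over all groupings of the ordered leaves into singletons and pairs of neighbors of the same sign. Each group receives a variable $\theta\in[S,R]\cap[-\ell,\ell]$, and these are integrated in increasing order, in the sense of It\^o. The integrand is obtained by applying \eqref{eq:vertex} to the following waves, with each $q$ summed over $\Lambda$.
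\begin{itemize}
\item The carrier holds the argument of $U_n^\pm$, with parallel wavenumber $\kappa$.
\item A singleton has wave vector $(q,0)$ and amplitude $\hat\psi_q(0)\,dW_q(\theta)$.
\item In a pair, the later leaf has wave vector $(q,\mu)$ and the earlier one $(-q,-\mu)$. The tensor product of their amplitudes is replaced by
\[
Q(q,\mu)\Big(\pi\delta(\mu)+i\,\mathrm{p.v.}\frac1\mu\Big)\frac{d\mu}{2\pi}\,d\theta .
\]
\end{itemize}
Here $\psi$, $W$ and $Q$ carry the sign of the leaf, and $U_0^\pm$ is the identity.
\end{definition}

\begin{remark}
The Dirac terms convert It\^o integrals into Stratonovich integrals, and the principal values are frequency shifts of the kind found in \cite{GNNP}. Apart from these shifts, $\sum_nU_n^\pm$ is the Picard series of the Stratonovich system
\[
-2\partial_SU^+(\kappa)=\B_\kappa\big(U^-(0)\dot Z^-(S),U^+(\kappa)\big),\qquad2\partial_RU^-(\kappa)=\B_\kappa\big(U^+(0)\dot Z^+(R),U^-(\kappa)\big),
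\]
with $U^\pm=I$ on $R=S$. Here $\B_\kappa$ is $\B$ with $\partial_3$ replaced by $i\kappa$, and
\[
\dot Z^\pm=\mathbf 1_{[-\ell,\ell]}\sum_qe^{iq\cdot x_\perp}\hat\psi_q^\pm(0)\dot W_q^\pm .
\]
At $\kappa=0$ this is reduced MHD with white noise data.
\end{remark}

\begin{theorem}\label{thm:limit}
Fix $0<\ell\le1$. There is an event $\Omega_0$, independent of $\eps$, with $\PP(\Omega_0)\ge1-Ce^{-c/\ell}$ and $\PP(\Omega_\eps\setminus\Omega_0)\to0$ as $\eps\to0$, for which the following hold.
\begin{itemize}
\item[(i)] On $\Omega_0$, the series $U^\pm=\sum_nU_n^\pm$ converges uniformly in $(R,S,\kappa)$, and $U^\pm(R,S;\kappa)$ is an isometry of $\V_\kappa$ into $L^2(\T^2;\mathbb C^3)$.
\item[(ii)] Define the modulated free waves
\[
\tilde z^\pm(t,\cdot,x_3)=\eps\int e^{i\kappa(x_3\pm t)}\,U^\pm\big(\eps^2(x_3+t),\eps^2(x_3-t);\kappa\big)\,\hat\zeta^\pm(\kappa)\,\frac{d\kappa}{2\pi},
\]
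where $\hat\zeta^\pm(\kappa)\in\V_\kappa$ is the Fourier transform in $x_3$. There are random variables $\delta_\eps\to0$ in probability such that, on $\Omega_\eps\cap\Omega_0$,
\[
|z^\pm-\tilde z^\pm|(t,x)\le\delta_\eps\,\eps\,(\zeta^\pm)^\star(x_3\pm t)\qquad\text{for all $t\ge0$ and all $x$.}
\]
In particular, $\mathbf 1_{\Omega_\eps\cap\Omega_0}\sup_{t\ge0}\|z^\pm(t)-\tilde z^\pm(t)\|_{L^2}\to0$ in probability.
\end{itemize}
\end{theorem}

\begin{proof}
\emph{Step 1: kernels.} Fix a tree and the horizontal wave vectors of its leaves. Compose the symbols \eqref{eq:vertex}, and include the factors $\hat\psi/\hat\varphi$ at the leaves and a smooth cut-off equal to one on $[-\kappa_0,\kappa_0]$ at the carrier. The result is a $C_c^\infty$ function of the $n+1$ parallel wavenumbers. It is therefore an average of translations of the leaves against a Schwartz function $m(\sigma,\sigma_1,\dots,\sigma_n)$, which is independent of $\eps$. Translations in $x_3$ commute with $I_\pm$ and distribute over products. By \eqref{eq:scalar},
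\begin{equation}\label{eq:kernel}
w_n^+[g]=\sum_{k,p}e^{ik\cdot x_\perp}\int K^\eps_{n,kp}(R,S;\sigma)\,g_p(r+\sigma)\,d\sigma ,
\end{equation}
where the sum is finite and each block $K^\eps_{n,kp}$ is a finite sum of terms
\[
2^{-n}\int m(\sigma,\vec\sigma)\,f^\eps_{\vec\sigma}(R,S)\,d\vec\sigma,\qquad f^\eps_{\vec\sigma}(R,S)=\int_{\Delta_{\mathcal T}(r,s)}\prod_{i=1}^n\xi_{j_i}(u_i+\sigma_i)\,du .
\]
The function $f^\eps_{\vec\sigma}$ is built from signals by products and the operators $I_\pm$. By Lemma \ref{lem:X},
\begin{equation}\label{eq:holder}
\sup|f^\eps_{\vec\sigma}|+\sup\frac{|f^\eps_{\vec\sigma}(R,S)-f^\eps_{\vec\sigma}(R',S')|}{((|R-R'|+|S-S'|)/\ell)^{2/5}}\le C_nH^n\prod_i\jb{\sigma_i}.
\end{equation}

\emph{Step 2: convergence of each term.} Split $\Delta_{\mathcal T}$ according to the admissible orderings, and consider the ordering $u_1<\dots<u_n$. A product of Wiener integrals is a sum, over partial pairings, of multiple Wiener--It\^o integrals (cf.\ \cite{Ja}). Give one variable $\theta\in[-\ell,\ell]$ to each pair and to each unpaired leaf, and substitute $u_i=\eps^{-2}\theta_i+y_i-\sigma_i$, where $\theta_i$ is the variable of the group containing $i$. After multiplication by $\eps^n$, the kernel belonging to a pairing is a constant times
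\[
\int\mathbf 1\big\{S<\theta_1+\eps^2(y_1-\sigma_1)<\dots<\theta_n+\eps^2(y_n-\sigma_n)<R\big\}\prod_i\varphi(y_i)\,dy ,
\]
integrated over the variables of the pairs. For almost every choice of the $\theta$'s, the indicator is eventually constant as $\eps\to0$. By dominated convergence, the kernels converge in $L^2$.

The limit vanishes unless every pair consists of neighbors. In that case it is the kernel of an iterated It\^o integral. A singleton contributes $dW_{j_i}(\theta)$. A pair $(i,i+1)$ contributes the covariation $d\jb{W_{j_i},W_{j_{i+1}}}(\theta)$ times
\[
\int_0^\infty(\varphi*\varphi)(y+\sigma_{i+1}-\sigma_i)\,dy=\int\hat\varphi(\mu)^2e^{i\mu(\sigma_{i+1}-\sigma_i)}\Big(\pi\delta(\mu)+i\,\mathrm{p.v.}\frac1\mu\Big)\frac{d\mu}{2\pi}.
\]
Thus $\eps^nf^\eps_{\vec\sigma}(R,S)$ converges in mean square for each $(R,S)$. The convergence holds in $L^2(\Omega;C_b)$ as well. Indeed, \eqref{eq:holder} gives equicontinuity, the moments of $\eps H$ are bounded, and for small $\eps$ the function depends only on the projections of $R$ and $S$ onto $[-\ell-1,\ell+1]$.

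We integrate against $m$, using \eqref{eq:holder} for domination. This yields kernels $K_n$, uniformly continuous in $(R,S)$, with
\begin{equation}\label{eq:conv}
\E\int\jb\sigma\sup_{R\ge S}|K_n|\,d\sigma<\infty,\qquad\E\int\jb\sigma\sup_{R\ge S}|\eps^nK_n^\eps-K_n|\,d\sigma\to0 .
\end{equation}
The integration in $\vec\sigma$ sets the parallel wavenumber of each singleton to $0$, and those of each pair to $\pm\mu$. The factors $\hat\varphi$ cancel. Hence $\int K_ne^{i\kappa\sigma}d\sigma$ is the operator $U_n^+$ of Definition \ref{def:U}.

\emph{Step 3: summation.} For a kernel $K$, put
\[
\|K\|=\sup\bigg|\sum_{k,p}e^{ik\cdot x_\perp}\int K_{kp}(R,S;\sigma)g_p(\sigma)\,d\sigma\bigg|,
\]
where the supremum is over $R\ge S$, $x_\perp\in\T^2$, and $g\in\V$ with $g^\star(0)\le1$. Proposition \ref{prop:key}, applied to translates of $g$, gives $\|K_n^\eps\|\le C_1(C_1H)^n$. By \eqref{eq:conv}, $\|\eps^nK_n^\eps-K_n\|\to0$ in probability.

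Let $H_0$ be the least number such that $\|K_n\|\le C_1(C_1H_0)^n$ for all $n\ge1$ and both signs. Along a sequence on which all the kernels converge almost surely, $H_0\le\liminf\eps H$. Fatou's lemma and Lemma \ref{lem:gauss} give
\begin{equation}\label{eq:H0}
\|H_0\|_{L^d}\le C\sqrt{d\ell},\qquad d\ge20 .
\end{equation}
Set $\Omega_0=\{C_1H_0\le1/2\}$. It has the stated probability. Its complement is the increasing union, over integers $m$, of the events that $\|K_n\|>C_12^{-n}+1/m$ for some $n\le m$ and some sign. Each of these meets $\Omega_\eps$ in a set whose probability tends to zero. Hence $\PP(\Omega_\eps\setminus\Omega_0)\to0$.

Given $f\in\V_\kappa$, test $K_n$ on fields whose Fourier transform is $P_{(p,\kappa')}f_p$ times an approximate identity at $\kappa'=\kappa$. This shows that
\begin{equation}\label{eq:Un}
\|U_n^+(R,S;\kappa)f\|_{L^\infty(\T^2)}\le C(C_1H_0)^n\|f\|_{L^2},
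\end{equation}
so the series converges on $\Omega_0$. By \eqref{eq:kernel}, part (ii) holds with
\[
\delta_\eps=\mathbf 1_{\Omega_\eps\cap\Omega_0}\sum_n\|\eps^nK_n^\eps-K_n\|,
\]
summed also over both signs. The $n$-th term is at most $2C_12^{-n}$ and tends to zero in probability, so $\delta_\eps\to0$ in probability. The $L^2$ statement follows from \eqref{eq:star}.

\emph{Step 4: isometry.} Fix $R\ge S$ and $g\in\V$. Put $g^\eps(x)=g(x_\perp,x_3-\eps^{-2}R)$ and $t=(R-S)/(2\eps^2)$. At the point $x_3=y+\eps^{-2}R-t$, formula \eqref{eq:kernel} reads
\[
\eps^nw_n^+[g^\eps]=\sum_{k,p}e^{ik\cdot x_\perp}\int\eps^nK^\eps_{n,kp}(R+\eps^2y,S+\eps^2y;\sigma)\,g_p(y+\sigma)\,d\sigma .
\]
By \eqref{eq:conv} and the continuity of $K_n$, this converges in $L^2(dx_\perp dy)$, in probability, to the field with Fourier transform $U_n^+(R,S;\kappa)\hat g(\kappa)$. Passing to the limit in \eqref{eq:cons}, we obtain, almost surely,
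\[
\sum_{i+j=n}\int\big\langle U_i^+\hat g(\kappa),U_j^+\hat g(\kappa)\big\rangle\,d\kappa=0,\qquad n\ge1 .
\]
Use this for countably many $(R,S)$ and countably many $g$ which concentrate in $\kappa$. By continuity, $\sum_{i+j=n}\langle U_i^+f,U_j^+f\rangle=0$ for all $R,S,\kappa$ and all $f\in\V_\kappa$. Summing over $n$ on $\Omega_0$ gives $\|U^+f\|_{L^2}=\|f\|_{L^2}$.
\end{proof}

\section{Anisotropy of the energy transfer}\label{sec:aniso}

For a bounded continuous function $\Phi$ on $\mathbb Z^2\times\R$, define the spectral energy at kinetic time $\tau\ge0$ by
\[
\mathcal E_\eps^\pm(\tau;\Phi)=\sum_k\int\Phi(k,\kappa)\,\big|\hat z^\pm(\eps^{-2}\tau,k,\kappa)\big|^2\frac{d\kappa}{2\pi}.
\]
Let $U^\pm_{kp}$ be the block of $U^\pm$ from the mode $p$ to the mode $k$. Evaluate it at $(R,S)=(\theta,\theta-2\tau)$ for the sign $+$, and at $(\theta+2\tau,\theta)$ for the sign $-$. The limiting spectral energy is
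\[
\mathcal E_0^\pm(\tau;\Phi)=\int_{-\ell}^\ell\sum_{k,p}\int\Phi(k,\kappa)\tr\big(U_{kp}^\pm\,Q^\pm(p,\kappa)\,(U_{kp}^\pm)^*\big)\frac{d\kappa}{2\pi}\,d\theta .
\]
In our notation, the collision operator for the energy derived in \cite{GNNP} is
\[
\mathcal K^\pm(\kk)=\frac12\sum_p\big(\kk\cdot Q^\mp(k-p,0)\kk\big)\Big(\tr\big(P_\kk Q^\pm(p,\kappa)\big)-\tr\big(P_{(p,\kappa)}Q^\pm(k,\kappa)\big)\Big).
\]

\begin{theorem}\label{thm:spectrum}
Fix $0<\ell\le1$, and let $\eps\to0$.
\begin{itemize}
\item[(i)] The spectrum converges, uniformly in time:
\[
\mathbf 1_{\Omega_\eps\cap\Omega_0}\sup_{\tau\ge0}\big|\mathcal E^\pm_\eps(\tau;\Phi)-\mathcal E_0^\pm(\tau;\Phi)\big|\to0\quad\text{in probability.}
\]
\item[(ii)] There is no parallel cascade. If $\Phi$ depends only on $\kappa$, then
\[
\mathbf 1_{\Omega_\eps}\sup_{\tau\ge0}\big|\mathcal E^\pm_\eps(\tau;\Phi)-\mathcal E^\pm_\eps(0;\Phi)\big|\to0\quad\text{in probability.}
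\]
\item[(iii)] With $m(\tau)=\ell^2-(\ell-\tau)_+^2$, for every $\tau\ge0$,
\[
\limsup_{\eps\to0}\bigg|\E\Big[\mathbf 1_{\Omega_\eps}\big(\mathcal E^\pm_\eps(\tau;\Phi)-\mathcal E^\pm_\eps(0;\Phi)\big)\Big]-m(\tau)\sum_k\int\Phi\,\mathcal K^\pm\frac{d\kappa}{2\pi}\bigg|\le C\ell^3\sup|\Phi| .
\]
\end{itemize}
\end{theorem}

\begin{proof}
(i) On $\Omega_\eps\cap\Omega_0$, the series for $z^+$ and $U^+$ converge geometrically, by Proposition \ref{prop:key}, \eqref{eq:star} and \eqref{eq:Un}. It thus suffices to treat the contribution of two fixed terms $z_i^+$ and $z_j^+$. These involve finitely many $k$ and a compact interval of $\kappa$, on which $\Phi(k,\cdot)$ is uniformly approximated by linear combinations of exponentials $e^{ih\kappa}$. So we need the limit of
\[
\eps^{i+j+2}\int z^+_{i,k}(t,x_3+h)\cdot\overline{z^+_{j,k}(t,x_3)}\,dx_3 .
\]
Insert \eqref{eq:kernel}. By \eqref{eq:star}, \eqref{eq:conv} and uniform continuity, we may replace $\eps^nK_n^\eps$ by $K_n$ and ignore the shift $\eps^2h$ in its slow variables. The error tends to zero in probability, uniformly in $t$.

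For any interval $A\subset\R$ and any $\sigma,\sigma'$, we have in mean square
\[
\eps^2\int_{\eps^2r\in A}\zeta^+_p(r+\sigma)\,\zeta^+_{p'}(r+\sigma')^*\,dr\to\delta_{pp'}\,|A\cap[-\ell,\ell]|\int e^{i\kappa(\sigma-\sigma')}Q^+(p,\kappa)\frac{d\kappa}{2\pi}.
\]
Indeed, the means converge, and Wick's formula shows that the variance is $O(\eps^2)$. For each sample, the functions $\theta\mapsto K_n(\theta,\theta-2\tau;\sigma)$, $\tau\ge0$, are bounded and equicontinuous. We approximate them on $[-\ell,\ell]$ by step functions, apply the last display, and integrate in the kernel variables, using \eqref{eq:conv} for domination. The limit, uniformly in $\tau$, is
\[
\int_{-\ell}^\ell\sum_p\int e^{ih\kappa}\tr\big(U^+_{i,kp}\,Q^+(p,\kappa)\,(U^+_{j,kp})^*\big)\frac{d\kappa}{2\pi}\,d\theta ,
\]
which is the corresponding term of $\mathcal E_0^+$.

(ii) The columns of $e^{ip\cdot x_\perp}\hat\psi^+_p(\kappa)$ lie in $\V_\kappa$. Since $U^+$ is an isometry,
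\[
\sum_k\tr\big(U^+_{kp}Q^+(p,\kappa)(U^+_{kp})^*\big)=\tr Q^+(p,\kappa).
\]
Hence $\mathcal E_0^+(\tau;\Phi)$ does not depend on $\tau$. The claim follows from (i) and $\PP(\Omega_\eps\setminus\Omega_0)\to0$.

(iii) Let $|\Phi|\le1$. By conservation of energy, $|\mathcal E^+_\eps|\le\eps^2\|\zeta^+\|_{L^2}^2$ on $\Omega_\eps$, and the right side is bounded in $L^2(\Omega)$. Also $|\mathcal E_0^+|\le C\ell$ on $\Omega_0$. By (i), we may therefore replace $\mathbf 1_{\Omega_\eps}\mathcal E^+_\eps$ by $\mathbf 1_{\Omega_0}\mathcal E^+_0$, at a cost $Ce^{-c/\ell}+o(1)$.

Expand $\mathcal E^+_0$ into terms containing $U_i^+$ and $U_j^+$. By \eqref{eq:H0} and \eqref{eq:Un}, the terms with $i+j\ge4$ contribute at most $C\ell\,\E H_0^4\le C\ell^3$. In the other terms, removing $\mathbf 1_{\Omega_0}$ costs $Ce^{-c/\ell}$. The terms with $i+j$ odd then vanish, by the symmetry $W\mapsto-W$, and the term $i=j=0$ does not depend on $\tau$.

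It remains to compute the terms with $i+j=2$. Let $A=[\theta-2\tau,\theta]\cap[-\ell,\ell]$. Definition \ref{def:U} gives
\[
U^+_{1,kp}=-\frac i2\bigg(\kk\cdot\hat\psi^-_{k-p}(0)\int_AdW^-_{k-p}\bigg)P_\kk ,
\]
so that
\[
\E\tr\big(U^+_{1,kp}Q^+(p,\kappa)(U^+_{1,kp})^*\big)=\frac{|A|}4\big(\kk\cdot Q^-(k-p,0)\kk\big)\tr\big(P_\kk Q^+(p,\kappa)\big).
\]
In $U_2^+$, only the term in which two leaves of sign $-$ form a pair has nonzero mean. It is diagonal in $k$, and
\[
\E\,U^+_{2,kk}=-\frac{|A|}4\sum_q\int\big(\kk\cdot Q^-(q,\mu)\kk\big)P_\kk P_{(k+q,\kappa+\mu)}\Big(\pi\delta(\mu)+i\,\mathrm{p.v.}\frac1\mu\Big)\frac{d\mu}{2\pi}.
\]
The principal value drops out of the real part of the trace against $Q^+(k,\kappa)$. Since $\kk\cdot Q^-(q,0)\kk$ is even in $q$,
\[
2\,\mathrm{Re}\tr\big(\E U^+_{2,kk}\,Q^+(k,\kappa)\big)=-\frac{|A|}4\sum_p\big(\kk\cdot Q^-(k-p,0)\kk\big)\tr\big(P_{(p,\kappa)}Q^+(k,\kappa)\big).
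\]
The two contributions add up to $\frac12|A|\,\mathcal K^+(\kk)$. Finally, $\frac12\int_{-\ell}^\ell|A|\,d\theta=m(\tau)$.
\end{proof}

\begin{remark}
Part (ii) is the prediction of \cite{SMM}. It holds exactly in the limit, and not only to leading order in $\ell$. The proof makes precise the picture in \cite{LG}, in which the head and the tail of a wave packet undergo the same distortion. Note also that, for $k\notin\Lambda$, the leading term of the limiting spectrum is a quadratic form in Brownian increments. The limit is thus in general random.
\end{remark}

\begin{remark}
On $\Omega_\eps$ the ideal solution is smooth. By the weak--strong stability estimate, Leray solutions of the viscous and resistive system with the same data converge to it in $L^2$, on bounded time intervals, as both diffusivities vanish. Theorem \ref{thm:spectrum} therefore holds for these solutions on bounded intervals of $\tau$, provided the diffusivities tend to zero fast enough with $\eps$.
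\end{remark}

\section{A scenario exhibiting a direct perpendicular cascade}\label{sec:scenario}

We conclude with unpolarized waves whose spectrum decreases with $|k|$. Let $k_{\max}\ge1$ and $\Lambda=\{|p|\le k_{\max}\}$. Let $a$ be positive and strictly decreasing on $[0,k_{\max}]$, and zero beyond. Let $\chi\in C_c^\infty(-\kappa_0,\kappa_0)$ be real and even, with $\chi(0)\ne0$. Take
\[
\hat\psi_p^\pm(\kappa)=a(|p|)^{1/2}\chi(\kappa)P_{(p,\kappa)} .
\]

\begin{theorem}
There are $c,\ell_0>0$ such that, for $\ell\le\ell_0$, $\tau\ge\ell$ and every $k_*\in[0,k_{\max}]$,
\[
\liminf_{\eps\to0}\E\Big[\mathbf 1_{\Omega_\eps}\big(\mathcal E_\eps^\pm(\tau;\mathbf 1_{|k|>k_*})-\mathcal E_\eps^\pm(0;\mathbf 1_{|k|>k_*})\big)\Big]\ge c\ell^2 .
\]
On the other hand, for every $\kappa_*>0$, the change of the energy in $\{|\kappa|>\kappa_*\}$ tends to zero in probability on $\Omega_\eps$, uniformly in time.
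\end{theorem}

\begin{proof}
With $\mathbf p=(p,\kappa)$, the collision operator becomes
\[
\mathcal K^\pm(\kk)=\chi(\kappa)^2\sum_{p\ne k}\omega(k,p)\big(a(|p|)-a(|k|)\big),
\]
where
\[
\omega(k,p)=\tfrac12\chi(0)^2a(|k-p|)\,|P_{(k-p,0)}\kk|^2\tr(P_\kk P_{\mathbf p})\ge0 .
\]
The weight $\omega$ is symmetric, because $P_{(k-p,0)}\kk=P_{(k-p,0)}\mathbf p$. Hence
\[
\sum_{|k|>k_*}\mathcal K^\pm(\kk)=\chi(\kappa)^2\sum_{|p|\le k_*<|k|}\omega(k,p)\big(a(|p|)-a(|k|)\big),
\]
and every term is non-negative. Take $p=(\lfloor k_*\rfloor,0)$ and $k=p+(1,0)$. Then $a(|p|)>a(|k|)$, $|P_{(k-p,0)}\kk|^2=\kappa^2$ and $\tr(P_\kk P_{\mathbf p})\ge1$. The integral over $\kappa$ is therefore bounded below by a positive constant, independently of $k_*$. Since $m(\tau)=\ell^2$, the first claim follows from Theorem \ref{thm:spectrum}(iii) for small $\ell$.

For the second claim, bound $\mathbf 1_{|\kappa|>\kappa_*}$ above and below by continuous functions. Then use Theorem \ref{thm:spectrum}(i) and (ii), together with the fact that the limiting parallel spectrum has a bounded density.
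\end{proof}

The total energy is of order $\ell$. Thus a fraction of it which does not vanish with $\eps$ crosses each perpendicular scale in the range, from larger to smaller scales, while in the limit none crosses any parallel scale.

\end{document}
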